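# A short construction of $\tilde C_2$-lattices without finite quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Titz Mite and Witzel found, by computer search, five non-residually finite lattices on exotic buildings of type $\tilde C_2$. We give a short proof of their existence theorem that uses no computer. For every $q=2^k\ge16$ we define a finite triangle complex by a formula. Its universal cover is an exotic $\tilde C_2$-building, and an elementary argument shows that its fundamental group has no non-trivial finite quotient. The groups obtained are pairwise not quasi-isometric.

## 1. Introduction

The *finite residual* $\Gamma^{(\infty)}$ of a group $\Gamma$ is the intersection of its finite-index subgroups. A Euclidean building is *exotic* if it is not a Bruhat–Tits building. The following is the main theorem of [TW25]. The first example appeared in [TW23].

**Theorem A (Titz Mite–Witzel).** *There are five finite triangle complexes whose universal covers are exotic buildings of type $\tilde C_2$ and whose fundamental groups are not residually finite. More precisely, their finite residuals have finite index. The buildings are pairwise not isomorphic and the groups are pairwise not quasi-isometric. The groups are $\mathrm{CAT}(0)$ and have property (T).*

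To my knowledge, [TW25] contains the only previous proof. It has four parts.

- The complexes are found by a computer search and given as lists of 45 or 160 triangles.
- Non-residual finiteness is inherited from lattices on products of trees, through results of Radu [Ra], Janzen–Wise [JW] and Caprace [Ca].
- Finiteness of the index takes a normal form algorithm and 695 rewriting steps for one example, and machine computations for the other four.
- Further machine computations determine the automorphism groups of the buildings and tell the buildings apart.

### What is new

We prove the following stronger statement without any of these four ingredients.

**Theorem B.** *For every $q=2^k$ with $k\ge4$ there is an explicit finite triangle complex $Y_q$, with universal cover $X_q$ and fundamental group $\Gamma_q$, such that:*

1. *$X_q$ is an exotic building of type $\tilde C_2$.*
2. *$\Gamma_q$ is infinite and has no non-trivial finite quotient. Thus $\Gamma_q^{(\infty)}=\Gamma_q$, and $\Gamma_q$ is not residually finite.*
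3. *$\Gamma_q$ is a $\mathrm{CAT}(0)$ group with property (T).*
4. *The $X_q$ are pairwise not isomorphic, and the $\Gamma_q$ are pairwise not quasi-isometric.*

Any five values of $q$ give Theorem A. The proof that $\Gamma_q$ has no non-trivial finite quotient (Section 3) is self-contained. It uses no previously known non-residually finite group and no normal subgroup theorem.

Our complexes differ from those of [TW25] and are larger. Each edge of $Y_q$ lies in $q$ or $q+2$ triangles, against 3 or 4 in their examples. We do not reprove the additional information that [TW25] gives about those particular examples.

### Sources of the ideas

The idea of placing an irreducible square complex inside a $\tilde C_2$-complex is due to Titz Mite and Witzel. The generalized quadrangle we use is due to Ahrens–Szekeres [AS] and Hall [Ha]. Kantor [Ka] and Essert [Es] built exotic $\tilde C_2$-lattices from explicit quadrangles, and our gluing is in that spirit.

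Lemma 3 is a direct form of Wise's anti-torus and doubling argument [Wi]; see also [BK]. The power series in Lemma 2 are of the kind used for lamplighter automata in [SS]. The new ingredients are the permutation $M$ of Section 2.2, which makes this argument run inside a building, and the collapse in Proposition 4.

### Standard results used

We quote four general facts about buildings. They are used only in Section 4, and none concerns finite quotients.

**(F1) Local recognition** [Ti81, Theorem 1]. Let $Y$ be a connected triangle complex with three types of vertices, each triangle having one vertex of each type. Suppose that every edge lies in at least three triangles. Suppose that the vertex links are generalized quadrangles for two of the types and complete bipartite graphs for the third. Then the universal cover of $Y$ is a thick building of type $\tilde C_2$. Like every Euclidean building, it is a complete $\mathrm{CAT}(0)$ space [AB, Theorem 11.16].

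**(F2) Bruhat–Tits thickness** [Ti79, §3.5]. In a locally finite Bruhat–Tits building of residue characteristic $p$, the number of chambers on any panel is one more than a power of $p$.

**(F3) Property (T)** [Op, Theorem 1.1]. A discrete group acting properly and cocompactly on a thick, locally finite $\tilde C_2$-building has property (T).

**(F4) Rigidity** ([KW, Theorem III], after [KL]). Quasi-isometric thick $\tilde C_2$-buildings are isometric after rescaling.

Facts (F1), (F3) and (F4) are quoted for the same purposes in [TW25].

## 2. The construction

Fix $q=2^k$ with $k\ge4$, and let $F=\mathbb F_q\subset E=\mathbb F_{q^2}$. All fields below have characteristic 2, so signs play no role.

### 2.1. The quadrangle

Put
$$D=\{0\}\cup\{d\in E: d^{q+1}=1\}.$$
This set has $q+2$ elements and the following two properties.

**(D1)** *Every element of $E$ is a sum of elements of $D$.*

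Indeed, $D$ is closed under multiplication, so its additive span is a subfield of $E$. This subfield has more than $q$ elements, so it is $E$.

**(D2)** *For $d\in D$ and $r\in E\setminus\{0\}$, there is exactly one pair $(t,d')\in F\times D$ with $r=t(d+d')$.*

To see this, view $E$ as an affine plane over $F$. A line $\{x+ty:t\in F\}$ contains at most two non-zero elements of $D$, because $(x+ty)^{q+1}=(x+ty)(x^q+ty^q)$ has degree two in $t$. A line through $0$ contains at most one, because $t^2y^{q+1}=1$ has only one solution in characteristic 2. So no three points of $D$ are collinear. Hence each of the $q+1$ lines through $d$ contains exactly one of the other $q+1$ points of $D$. This is (D2).

Now define an incidence geometry. Its *points* are the pairs $(i,p)\in F\times E$. Its *lines* are the pairs $\ell=(z,d)\in\mathcal L:=E\times D$. We regard a line as the function
$$\ell\colon F\to E,\qquad \ell(i)=z+id,$$
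and say that $(i,p)$ lies on $\ell$ if $\ell(i)=p$.

Each line has $q$ points, each point is on $q+2$ lines, and two distinct lines share at most one point. Suppose that $(i,p)$ is not on $\ell=(z,d)$. The lines through $(i,p)$ are the functions $j\mapsto p+(i+j)d'$ with $d'\in D$. Such a function agrees with $\ell$ at $j$ if and only if
$$p+\ell(i)=(i+j)(d+d').$$
By (D2), this holds for exactly one pair $(j,d')$. Thus the geometry is a generalized quadrangle. We denote its incidence graph by $Q$. In particular, $Q$ is connected.

### 2.2. A permutation of $F$

Choose $\xi$ with $F=\mathbb F_2(\xi)$, so that $1,\xi,\dots,\xi^{k-1}$ is a basis of $F$ over $\mathbb F_2$. Let $U$ be the span of $\xi^3,\dots,\xi^{k-1}$. It is non-zero because $k\ge4$.

Take a separate field $\mathbb F_4=\{0,1,\omega,\omega^{-1}\}$, where $\omega^{-1}=\omega^2=1+\omega$. Let $\iota\colon\mathbb F_4\to F$ be the *additive* map with $\iota(1)=1$ and $\iota(\omega)=\xi$. Every element of $F$ can be written uniquely as
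$$[c,e,u]:=\iota(c)+e\xi^2+u\qquad(c\in\mathbb F_4,\ e\in\mathbb Z/2,\ u\in U),$$
and addition is coordinatewise. Call this element *even* if $e=0$ and *odd* if $e=1$. Define a permutation $M$ of $F$ by
$$M[c,0,u]=[\omega c,0,u],\qquad M[c,1,u]=[\omega^{-1}c,1,u].$$

### 2.3. The complex

The complex $Y=Y_q$ has the following cells.

- **Vertices:** $v_a$ for $a\in F$, $w_b$ for $b\in F$, and the lines $\ell\in\mathcal L$.
- **Short edges:** one edge from each $\ell$ to each $v_a$, and one from each $\ell$ to each $w_b$.
- **Long edges:** an edge $(a,b,p)$ from $v_a$ to $w_b$, for all $a,b\in F$ and $p\in E$.
- **Triangles:** for all $a,b\in F$ and $\ell\in\mathcal L$, one triangle with vertices $v_a,w_b,\ell$. Its long side is
$$\bigl(a,\ b,\ \ell(M(a+b))\bigr).$$

Clearly $Y$ is finite and connected.

**Lemma 1.** *The link of each $\ell$ is $K_{q,q}$. The link of each $v_a$ and of each $w_b$ is $Q$. Short edges lie in $q$ triangles, and long edges lie in $q+2$.*

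*Proof.* The vertex $\ell$ lies in exactly one triangle for each pair $(a,b)$, so its link is $K_{q,q}$.

The short edges at $v_a$ correspond to the lines. Since $b\mapsto M(a+b)$ is a bijection, the long edges at $v_a$ correspond to the points, via $(a,b,p)\mapsto(M(a+b),p)$. A short and a long edge at $v_a$ lie in a common triangle exactly when the line contains the point, and this triangle is then unique. So the link of $v_a$ is $Q$. The same argument applies to $w_b$. The last assertion follows from the vertex degrees of $Q$. ∎

## 3. There are no finite quotients

Let $\rho\colon\pi_1(Y)\to G$ be a homomorphism to a finite group. We show that $\rho$ is trivial.

The short edges that contain $v_0$ or the line $(0,0)$ form a spanning tree of $Y$. After contracting this tree, each oriented edge becomes a loop, and $\rho$ assigns it a *label* in $G$. The label of an edge path is the product of the labels along it. Paths that are homotopic relative to their endpoints have the same label.

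Let $\alpha_a(\ell)$ be the label of $\ell\to v_a$, let $\beta_b(\ell)$ be the label of $\ell\to w_b$, and let $\gamma_{a,b}(p)$ be the label of $(a,b,p)$. The triangles and the tree give
$$\alpha_a(\ell)\,\gamma_{a,b}\bigl(\ell(M(a+b))\bigr)=\beta_b(\ell),\tag{1}$$
$$\alpha_0(\ell)=\alpha_a(0,0)=\beta_b(0,0)=1,\tag{2}$$
for all $a,b\in F$ and $\ell\in\mathcal L$. We must show that all labels equal $1$.

The plan is to map a large rectangle into $Y$. Its left side will be a $|G|$-th power, and its right side will differ from the left side only in the last edge. This gives one new family of relations in $G$, which then forces all labels to be trivial. The rectangle comes from the following array.

**Lemma 2.** *Let $N\ge1$ and $c\in\mathbb F_4$. There is a function $\varphi\colon\mathbb Z_{\ge0}^2\to\mathbb F_4$ such that*
$$\varphi(m+1,n)+\varphi(m,n+1)=\omega\bigl(\varphi(m,n)+\varphi(m+1,n+1)\bigr)\tag{3}$$
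*for all $m,n$, and*
$$\varphi(0,n)=0\ \text{ for all } n,\qquad \varphi(2N,n)=0\ \text{ for } n<N,\qquad \varphi(2N,N)=c.$$

*Proof.* Let $\varphi(m,n)$ be the coefficient of $s^m$ in the power series
$$P_n=s\,(1+\omega s)^n(\omega+s)^{N-1-n}\in\mathbb F_4[[s]].$$
Comparing the coefficients of $s^{m+1}$ in $(1+\omega s)P_n=(\omega+s)P_{n+1}$ gives (3). Every $P_n$ has constant term $0$. For $n<N$, the series $P_n$ is a polynomial of degree $N$, so $\varphi(2N,n)=0$.

By division with remainder, $P_N=s(1+\omega s)^N/(\omega+s)$ is a polynomial of degree $N$ plus
$$\frac{r}{\omega+s}=r\sum_{m\ge0}\omega^{-m-1}s^m,\qquad\text{where } r=\omega(1+\omega^2)^N\ne0.$$
Hence $\varphi(2N,N)\neq0$. Multiplying $\varphi$ by a suitable constant makes this value equal to $c$. ∎

The next lemma is the only place where the finiteness of $G$ is used.

**Lemma 3.** *For $c\in\mathbb F_4$ and $d\in D$, the label $\alpha_{\iota(c)}(z,d)$ does not depend on $z\in E$.*

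*Proof.* **Squares.** Fix $z\in E$ and $d'\in D\setminus\{d\}$. For $x,y\in F$ consider the lines
$$\ell_x=\bigl(z+x(d+d'),\,d\bigr),\qquad \ell'_y=\bigl(z+y(d+d'),\,d'\bigr).$$
Since $\ell_x(i)+\ell'_y(i)=(x+y+i)(d+d')$, they agree at $i=x+y$. So if $x+y=M(a+b)$, the triangles on $v_a,w_b,\ell_x$ and on $v_a,w_b,\ell'_y$ have the same long side. Therefore
$$x+y=M(a+b)\ \Longrightarrow\ \text{the 4-cycle } v_a,\ \ell_x,\ w_b,\ \ell'_y\ \text{ is null-homotopic in } Y.\tag{4}$$

**The rectangle.** Let $N=4|G|$, and take $\varphi$ from Lemma 2 for these $N$ and $c$. Fix $u\in U$ and put
$$\Phi=\Phi(m,n)=\bigl[\varphi(m,n),\ \lfloor m/2\rfloor+\lfloor n/2\rfloor,\ nu\bigr]\in F.$$
Send each integer point $(m,n)$ of the rectangle $R=[0,2N]\times[0,N]$ to a vertex of $Y$, as follows.

| | $m$ even | $m$ odd |
|---|---|---|
| $n$ odd | $\ell_\Phi$ | $w_\Phi$ |
| $n$ even | $v_\Phi$ | $\ell'_\Phi$ |

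The images of adjacent points are joined by a unique short edge. So this defines a map on the unit grid of $R$.

Consider the unit square with lower left corner $(m,n)$, and put $t=\varphi(m,n)+\varphi(m+1,n+1)$. By (3) and the identity $\lfloor j/2\rfloor+\lfloor (j+1)/2\rfloor=j$, the sums of $\Phi$ along its two diagonals are
$$\begin{aligned}S&=\Phi(m,n)+\Phi(m+1,n+1)=[\,t,\ m+n,\ u\,],\\ S'&=\Phi(m+1,n)+\Phi(m,n+1)=[\,\omega t,\ m+n,\ u\,].\end{aligned}$$
If $m+n$ is even, the $v$- and $w$-corners lie on the first diagonal, and $M(S)=S'$. If $m+n$ is odd, they lie on the second diagonal, and $M(S')=S$. In both cases (4) applies, so the map extends over the square.

The map therefore extends over $R$. Orienting the sides of $R$ upwards and to the right, their labels satisfy
$$(\text{bottom})\,(\text{right})=(\text{left})\,(\text{top}).\tag{5}$$

**The four sides.** Since $\varphi(0,n)=0$, the left side runs $|G|$ times around the loop
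$$v_0\to\ell_u\to v_{\xi^2}\to\ell_{\xi^2+u}\to v_0 .$$
Its label is a $|G|$-th power, and so equals $1$.

As $N$ is even, the right side is the same path, except that its last edge goes from $\ell_{\xi^2+u}$ to $v_{\iota(c)}$ instead of $v_0$. The edge that was replaced has label $1$ by (2). So the right side has label $\alpha_{\iota(c)}(\ell_{\xi^2+u})$.

On the bottom and top sides $n$ is even, so $nu=0$. These two paths do not depend on $u$.

By (5), the label $\alpha_{\iota(c)}(\ell_{\xi^2+u})$ does not depend on $u$. Compare $u=0$ with $u=\xi^3$. Since $z$ was arbitrary, the function $\alpha_{\iota(c)}(\,\cdot\,,d)$ on $E$ is invariant under translation by $\xi^3(d+d')$. This holds for every $d'\in D$, trivially so for $d'=d$. Because $0\in D$, the additive span of the elements $d+d'$ contains $D$, and so it equals $E$ by (D1). Hence the function is constant. ∎

**Proposition 4.** *The homomorphism $\rho$ is trivial.*

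*Proof.* By Lemma 3 we may write $\alpha_{\iota(c)}(z,d)=h_c(d)$. Put $f_b=\gamma_{0,b}\colon E\to G$. By (1) and (2), we have $h_c(0)=1$ and $f_b(0)=1$.

Fix $b\in F$ and $c\in\mathbb F_4\setminus\{0\}$. Put $i=M(b)$ and $j=M(\iota(c)+b)$. By the definition of $M$,
$$\delta:=i+j=\begin{cases}\iota(\omega c)&\text{if $b$ is even},\\ \iota(\omega^{-1}c)&\text{if $b$ is odd}.\end{cases}$$
Relation (1), for $a=0$ and for $a=\iota(c)$, gives
$$f_b(z+id)=\beta_b(z,d)=h_c(d)\,\gamma_{\iota(c),b}(z+jd)\qquad(z\in E,\ d\in D).$$
Taking $d=0$ shows that $\gamma_{\iota(c),b}=f_b$. Substituting $p=z+jd$ then gives $f_b(p+\delta d)=h_c(d)f_b(p)$ for all $p\in E$ and $d\in D$. By induction,
$$f_b\bigl(\delta\,(d_1+\dots+d_n)\bigr)=h_c(d_1)\cdots h_c(d_n)\qquad(d_1,\dots,d_n\in D).\tag{6}$$

We draw two conclusions from (6) and (D1). First, as $\delta\ne0$, each $f_b$ is a homomorphism $(E,+)\to G$. Second, the right side of (6) does not depend on $b$. So for every even $b$ and every odd $b'$,
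$$f_b\bigl(\iota(\omega c)\,p\bigr)=f_{b'}\bigl(\iota(\omega^{-1}c)\,p\bigr)\qquad(p\in E).$$
For $c=\omega^{-1}$ and for $c=1$, this reads
$$f_b(p)=f_{b'}(\xi p),\qquad f_b(\xi p)=f_{b'}\bigl((1+\xi)p\bigr).$$
Hence $f_{b'}(\xi^2p)=f_{b'}((1+\xi)p)$ for all $p$. So the homomorphism $f_{b'}$ is trivial on $(1+\xi+\xi^2)E$. This set is all of $E$, because $1,\xi,\xi^2$ are linearly independent. Thus $f_{b'}\equiv1$, and then also $f_b\equiv1$.

Relation (1) with $a=0$ now gives $\beta_b\equiv1$ for all $b\in F$. So (1) becomes
$$\alpha_a(\ell)=\gamma_{a,b}\bigl(\ell(M(a+b))\bigr)^{-1}.$$
For fixed $a$, the element $M(a+b)$ runs through $F$ as $b$ does. Hence $\alpha_a$ takes the same value on any two lines with a common point. Since $Q$ is connected, $\alpha_a$ is constant, and $\alpha_a\equiv1$ by (2). The last display then gives $\gamma_{a,b}\equiv1$. All labels are trivial, so $\rho$ is trivial. ∎

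## 4. Proof of Theorem B

**(1)** By Lemma 1 and (F1), $X_q$ is a thick, locally finite building of type $\tilde C_2$. Some of its panels lie in $(q-1)+1$ chambers and the others in $(q+1)+1$. The numbers $q-1$ and $q+1$ are coprime and greater than $1$, so they are not powers of the same prime. By (F2), $X_q$ is exotic.

**(2)** The building $X_q$ is unbounded and $Y_q$ is compact, so $\Gamma_q$ is infinite. It has no non-trivial finite quotient by Proposition 4. Every finite-index subgroup contains a normal one, so $\Gamma_q^{(\infty)}=\Gamma_q\neq1$.

**(3)** The group $\Gamma_q$ acts properly and cocompactly by isometries on the $\mathrm{CAT}(0)$ space $X_q$. It has property (T) by (F3).

**(4)** The largest number of triangles on an edge of $X_q$ is $q+2$. This number is a topological invariant, since at an interior point of an edge lying in $n$ triangles the second local homology group has rank $n-1$, and there are only countably many vertices. So the $X_q$ are pairwise not homeomorphic, and in particular not isomorphic. By (F4) they are pairwise not quasi-isometric. By the Švarc–Milnor lemma, the same holds for the $\Gamma_q$. ∎

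This proves Theorem B, and with it Theorem A.

**Remark 1 (vertex-regular lattices).** The lattices of [TW25] act regularly on the special vertices of each type. This can be arranged here too. Let $t\in F$ act on $Y_q$ by
$$v_a\mapsto v_{a+t},\quad w_b\mapsto w_{b+t},\quad (z,d)\mapsto(z+t,d),\quad (a,b,p)\mapsto(a+t,b+t,p+t).$$
This action preserves triangles and types and is free on vertices, so it is free. The quotient has one special vertex of each type. Its fundamental group therefore acts regularly on the special vertices of each type in $X_q$. The finite residual of this group is $\Gamma_q$, which has index $q$.

**Remark 2 (simplicity).** By the normal subgroup theorem of Lécureux and Witzel [LW, Theorem A], every non-trivial normal subgroup of a group acting faithfully, properly and cocompactly on an irreducible two-dimensional Euclidean building has finite index. Together with Theorem B, it shows that every $\Gamma_q$ is simple. Hence there are infinitely many quasi-isometry classes of simple $\mathrm{CAT}(0)$ groups with property (T). This remark is our only use of [LW].
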